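\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\jt}{\langle t\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\title[Damped waves without geometric control]{Matsumura estimates and the critical exponent for the damped wave equation without geometric control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equation
\[
\partial_t^2u-\Delta u+a(x)\partial_tu=0
\]
in $\R^n$, where the bounded coefficient $a\ge0$ is only assumed to be uniformly positive on a relatively dense family of balls of fixed radius. We assume neither periodicity nor a geometric control condition. We prove the Matsumura estimates and the diffusion phenomenon in every dimension, with a high frequency part that decays by a factor $t^{-1/2}$ for each derivative of the data. For uniformly continuous $a$ the assumption is also necessary. The main step is to show that the free Schr\"odinger equation is observable from every such family of balls, in any time. We then turn to the nonlinear problem with finite energy data in $L^r$, $1\le r\le2$. In the plane, the critical exponent is $1+r$ for every such damping, exactly as for $a\equiv1$. In each dimension $n\ge3$, a single undamped layer makes small compactly supported data blow up above the Fujita exponent.
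\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Waves in a medium with friction are governed by
\begin{align}\label{ldw}
\left\{\begin{array}{ll}
\partial_t^2u-\Delta u+a(x)\partial_tu=0,&(t,x)\in(0,\infty)\times\R^n,\\
u(0,x)=u_0(x),\ \partial_tu(0,x)=u_1(x),&x\in\R^n.
\end{array}\right.
\end{align}
Throughout the paper $a\in L^\infty(\R^n)$ and $a\ge0$, and we write $U=(u_0,u_1)$. For $a\equiv1$, the theory starts from the estimate of Matsumura \cite{Ma},
\begin{align}\label{mat}
\|u(t)\|_{L^2}\lesssim\jt^{-\frac n2\left(\frac1q-\frac12\right)}\|U\|_{L^q}+e^{-ct}\|U\|_{H^1\times L^2},\qquad 1\le q\le2.
\end{align}
The first term is the decay rate of the heat equation, and the second comes from the high frequencies. Ikeda, Inui, Okamoto and Wakasugi \cite{IIOW} extended \eqref{mat} to $L^p$-$L^q$ estimates with the sharp derivative loss, and applied them to the critical exponent of the nonlinear problem. We ask how much of the medium has to be dissipative for this theory to hold.

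Most results for variable $a$ require $a>0$ everywhere, or outside a compact set (see \cite{Na,ITY,Wa} and the references therein). A weaker requirement is the geometric control condition: the averages of $a$ over all line segments of some fixed length have a positive lower bound. Under this condition, Burq and Joly \cite{BJ} proved exponential decay for the damped Klein--Gordon equation, and Joly and Royer \cite{JR} proved the diffusion phenomenon for \eqref{ldw} in asymptotically periodic media.

Geometric control already fails for a lattice of small dampers, which leaves infinite corridors open. For periodic damping, Wunsch \cite{Wu} showed that the high frequencies still decay polynomially, with a loss of derivatives. For general arrangements of dampers, the known decay is, to our knowledge, only logarithmic \cite{BJ,GJM}. A remainder of that size hides the diffusive term in \eqref{mat}, however smooth the data are.

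We call a measurable set $\omega\subset\R^n$ \emph{relatively dense} if there are $\ell,\delta>0$ such that every ball of radius $\ell$ contains a ball of radius $\delta$ which lies in $\omega$. Our only assumption on the damping is
\begin{align}\label{A}
a\ge a_0\ \text{ on a relatively dense set, for some constant }a_0>0.\tag{A}
\end{align}
Let $\A U=(u_1,\Delta u_0-au_1)$ be the generator of \eqref{ldw} on $H^1\times L^2$, and put
\[
\|U\|_k=\sum_{j=0}^k\|\A^jU\|_{H^1\times L^2}.
\]
This is equivalent to the norm of $H^{k+1}\times H^k$ for $k=0,1$, and for all $k$ if $a$ is smooth with bounded derivatives.

\begin{theorem}[Matsumura estimates]\label{thm_mat}
Let $n\ge1$ and assume \eqref{A}. Let $1\le q\le2$, $\nu=\frac n2(\frac1q-\frac12)$, and let $k\ge0$ be an integer. Then the solution of \eqref{ldw} satisfies
\begin{align*}
\|u(t)\|_{L^2}&\lesssim\jt^{-\nu}\|U\|_{L^q}+\jt^{-\frac{k+1}2}\|U\|_k,\\
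\|\nabla u(t)\|_{L^2}&\lesssim\jt^{-\nu-\frac12}\|U\|_{L^q}+\jt^{-\frac k2}\|U\|_k,\\
\|\partial_tu(t)\|_{L^2}&\lesssim\jt^{-\nu-1}\|U\|_{L^q}+\jt^{-\frac k2}\|U\|_k
\end{align*}
for $t\ge0$, whenever the right-hand sides are finite.
\end{theorem}

\begin{remark}
{\rm (i)} For uniformly continuous $a$, the condition \eqref{A} is necessary. If it fails, then for every $j$ there is a ball of radius $j$ on which $a\le1/j$. Place a fixed $C_0^\infty$ datum at its center. By finite propagation speed, the energy at any fixed time tends to the initial energy as $j\to\infty$. Hence the last two estimates cannot both hold with $k=1$.

\noindent{\rm (ii)} Some loss of derivatives is unavoidable when there are undamped corridors. The rate $t^{-1/2}$ per derivative is the one obtained for general periodic damping in \cite{AL,Wu}. We do not claim that it is optimal.
\end{remark}

The leading term solves a degenerate parabolic equation. Let $\G$ be the operator-valued distribution, supported in $t\ge0$, whose Laplace transform is $(-\Delta+za)^{-1}$. Thus $v=\G g$ solves $a\partial_tv-\Delta v=\delta(t)g$, and $\G(t)=e^{t\Delta}$ if $a\equiv1$. We shall see that $\G(t)$ is a bounded operator on $L^2$ for each $t>0$.

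\begin{theorem}[Diffusion phenomenon]\label{thm_diff}
Under the assumptions of Theorem \ref{thm_mat}, for $t\ge1$,
\[
\|u(t)-\G(t)(au_0+u_1)\|_{L^2}\lesssim t^{-\nu-1}\|U\|_{L^q}+t^{-\frac{k+1}2}\|U\|_k.
\]
\end{theorem}

On compact manifolds, polynomial decay of damped waves follows from observability of the Schr\"odinger equation \cite{AL}. What was missing in our setting is this observability, and it is the main new ingredient of the paper.

\begin{theorem}[Observability]\label{thm_obs}
Let $n\ge1$, $T>0$, and let $\omega\subset\R^n$ be relatively dense with parameters $\ell,\delta$. Then there is $C=C(n,\ell,\delta,T)$ such that
\[
\|f\|_{L^2(\R^n)}^2\le C\int_0^T\|e^{it\Delta}f\|_{L^2(\omega)}^2\,dt,\qquad f\in L^2(\R^n).
\]
\end{theorem}

\begin{remark}
Observability from thick sets is known for $n=1$ \cite{HWW,MP}. For $n\ge2$ it is known for periodic open sets \cite{Wu,Ta}, as a counterpart of results on the torus going back to \cite{Ja}. It is also known for periodic measurable sets in the plane \cite{LM}, and under additional dynamical conditions \cite{GK}. We know of no earlier proof for general relatively dense sets when $n\ge2$. Thick measurable sets which contain no balls are not covered by our argument.
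\end{remark}

The idea is to prove a weak inequality near the origin of phase space by compactness and unique continuation, and then to average it over all translations and Galilean boosts. A boost makes $\omega$ move fast, but leaves it relatively dense at each instant. The passage from a local to a global inequality has the same spirit as the selection of good cubes by Kovrijkine \cite{Ko}.

Next we consider the nonlinear problem
\begin{align}\label{dw}
\left\{\begin{array}{ll}
\partial_t^2u-\Delta u+a(x)\partial_tu=\N(u),&(t,x)\in(0,\infty)\times\R^n,\\
u(0,x)=u_0(x),\ \partial_tu(0,x)=u_1(x),&x\in\R^n,
\end{array}\right.
\end{align}
for real-valued $u$, where
\begin{align}\label{N}
\N(0)=0,\qquad|\N(u)-\N(v)|\le C(|u|+|v|)^{p-1}|u-v|
\end{align}
with $p>1$, and $p\le\frac n{n-2}$ if $n\ge3$. Then $\N$ is Lipschitz from bounded sets of $H^1$ to $L^2$. Hence \eqref{dw} has a unique maximal solution with $(u,\partial_tu)$ continuous in $H^1\times L^2$, and it is global unless this norm blows up in finite time.

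For $a\equiv1$ and compactly supported finite energy data, the critical exponent is the Fujita exponent $1+\frac2n$ in all dimensions \cite{TY,Zh}. For data in $L^r$ it is $1+\frac{2r}n$, in the ranges of $n$ and $r$ treated in \cite{IO,IIOW}. The critical power belongs to the global existence case if $r>1$ \cite{IIOW}. See \cite{So} for exterior domains and \cite{IIW} for data outside $L^2$. In the plane, the global existence result holds under \eqref{A} alone, and without extra regularity of the data.

\begin{theorem}[Global existence for small data]\label{thm_gwp}
Let $n=2$ and assume \eqref{A} and \eqref{N}. Let $1\le r\le2$, and let $p\ge1+r$ if $r>1$ and $p>2$ if $r=1$. Then there is $\varepsilon_0>0$ such that the solution of \eqref{dw} is global whenever
\[
\varepsilon:=\|u_0\|_{H^1\cap L^r}+\|u_1\|_{L^2\cap L^r}\le\varepsilon_0.
\]
Moreover, with $m=\min\{p-1,2\}$,
\[
\sup_{t\ge0}\|(\nabla u,\partial_tu)(t)\|_{L^2}+\|u\|_{L^{2m}((0,\infty)\times\R^2)}\lesssim\varepsilon.
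\]
\end{theorem}

The range of $p$ is sharp, by the standard test function method of \cite{Zh}.

\begin{proposition}[Blow-up in the subcritical case]\label{prop_bu}
Let $\N(u)=|u|^p$. The solution of \eqref{dw} is not global in either of the following cases:
\begin{itemize}
\item[(i)] $p\le1+\frac2n$, $au_0+u_1\in L^1$ and $\int(au_0+u_1)\,dx>0$;
\item[(ii)] $1<r\le2$, $p<1+\frac{2r}n$, $u_0=0$ and $u_1=\varepsilon\langle x\rangle^{-k}$, with $\varepsilon>0$ and $\frac nr<k<\frac2{p-1}$.
\end{itemize}
\end{proposition}

Thus any relatively dense array of arbitrarily small and weak dampers lowers the critical exponent in the plane from the Strauss exponent $\frac{3+\sqrt{17}}2$ to the Fujita exponent $2$. In higher dimensions the analogue of Theorem \ref{thm_gwp} is false for $r=1$. Let $p_*(n)$ be the positive root of
\[
(3n-2)p^2-(3n-8)p-18=0.
\]
We will check that $p_*(n)>1+\frac2n$ for $n\ge3$. For example, $p_*(3)=\frac{1+\sqrt{505}}{14}>\frac53$.

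\begin{theorem}[Blow-up above the Fujita exponent]\label{thm_bu}
Let $n\ge3$ and $\N(u)=|u|^p$ with
\[
1+\frac2n\le p<\min\left\{p_*(n),\frac n{n-2}\right\}.
\]
Assume that $a=0$ for $|x_n|<1$ and $a=1$ for $1<|x_n|<2$. Then for every $\varepsilon>0$ there is $u_1\in C_0^\infty(\{|x|<3\})$ with $\|u_1\|_{L^\infty}\le\varepsilon$ such that the solution of \eqref{dw} with data $(0,u_1)$ blows up in finite time.
\end{theorem}

\begin{remark}
The coefficient in Theorem \ref{thm_bu} may be periodic, or equal to $1$ outside the layer $|x_n|<1$. Then Theorems \ref{thm_mat} and \ref{thm_diff} apply, so smooth linear solutions behave diffusively, and yet the Fujita exponent is not critical in the energy class. The cause is a wave of frequency $\lambda$ guided along the layer. It survives for a time $\lambda^{3/2}$, the scale found on the torus by Nonnenmacher \cite[Appendix B]{AL} (see also \cite{St}), and meanwhile it feeds the low frequencies through $|u|^p$. We do not determine the exact critical exponent for $n\ge3$.
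\end{remark}

In Section 2 we prove Theorem \ref{thm_obs}. Section 3 contains the proofs of Theorems \ref{thm_mat} and \ref{thm_diff}. Theorem \ref{thm_gwp} is proved in Section 4, and the blow-up results in Section 5.

We write $\jt=(1+t^2)^{1/2}$, $\Box=\partial_t^2-\Delta$ and $\partial u=(\nabla u,\partial_tu)$. The norm and the inner product of $L^2(\R^n)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and $\|\cdot\|_{q\to s}$ is the operator norm from $L^q$ to $L^s$. We put $\nu(q,s)=\frac n2(\frac1q-\frac1s)$. The symbol $L^q_{t,x}$ means $L^q((0,\infty)\times\R^n)$. The Fourier transform in time is $\hat\rho(\tau)=\int e^{-it\tau}\rho(t)\,dt$, and $*$ denotes convolution in time.

\section{Observability from relatively dense sets}

We begin with a unique continuation property for tempered solutions.

\begin{lemma}\label{lem_uc}
Let $f\in\mathcal S'(\R^n)$ and let $B$ be an open ball. If $e^{it\Delta}f=0$ in $B$ for all $t$ in a set of positive measure, then $f=0$.
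\end{lemma}

\begin{proof}
Let $\phi\in C_0^\infty(B)$ and $F(t)=\langle e^{it\Delta}f,\phi\rangle$. For $\psi\in\mathcal S$, the map $t\mapsto e^{-it|\xi|^2}\psi(\xi)\in\mathcal S$ is continuous in $\operatorname{Im}t\le0$ and holomorphic in the interior, and its seminorms grow polynomially in $t$. Hence, for large $M$, the function $(t-i)^{-M}F(t)$ extends to a bounded holomorphic function in the lower half-plane, continuous up to the boundary. It vanishes on a boundary set of positive measure, so it vanishes identically by the theorem of F. and M. Riesz. Taking $t=-i$, we get $e^{\Delta}f=0$ in $B$. Since $e^\Delta f$ is real analytic, it vanishes in $\R^n$, and so $f=0$.
\end{proof}

Fix a nonzero $\zeta\in C_0^\infty(\{|x|<\delta\})$ with $0\le\zeta\le1$. In each ball of radius $\ell$ centered at a point of $3\ell\mathbb Z^n$, choose a ball of radius $\delta$ which lies in $\omega$. Let $\chi$ be the sum of the translates of $\zeta$ to these disjoint balls. Then $0\le\chi\le\mathbf 1_\omega$.

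Put $Q=[-3\ell,3\ell]^n$, and let $\mathcal K$ be the set of $b\in L^\infty((0,T)\times\R^n)$ such that
\[
b\ge0,\qquad|\partial_x^\alpha b|\le\|\partial^\alpha\zeta\|_{L^\infty}\ \text{ for all }\alpha,\qquad\int_Qb(t,x)\,dx\ge\int\zeta\,dx\ \text{ for a.e. }t.
\]
No regularity in $t$ is required. These conditions are stable under weak-$*$ limits, so $\mathcal K$ is weak-$*$ sequentially compact. Moreover,
\begin{align}\label{boost}
b_{y,\eta}(t,x):=\chi(x+y+2t\eta)\in\mathcal K\qquad\text{for all }y,\eta\in\R^n.
\end{align}

Let $(h_\alpha)_{\alpha\in\mathbb Z_{\ge0}^n}$ be the orthonormal basis of Hermite functions. Let $X$ be the Hilbert space of tempered distributions with the norm
\[
\|f\|_X^2=\sum_\alpha(1+|\alpha|)^{-n-1}|\langle f,h_\alpha\rangle|^2,
\]
and put $c_n=\sum_\alpha(1+|\alpha|)^{-n-1}<\infty$. The Hermite coefficients of a Schwartz function decay rapidly, so $\mathcal S$ embeds continuously in the dual of $X$.

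\begin{lemma}\label{lem_loc}
For every $\epsilon>0$ there is $C_\epsilon$ such that, for all $f\in L^2$ and $b\in\mathcal K$,
\[
|\langle f,h_0\rangle|^2\le\epsilon\|f\|_X^2+C_\epsilon\int_0^T\|b(t)e^{it\Delta}f\|_X^2\,dt.
\]
\end{lemma}

\begin{proof}
Otherwise there are $f_j\in L^2$ and $b_j\in\mathcal K$ with
\[
\langle f_j,h_0\rangle=1,\qquad\|f_j\|_X^2\le\frac1\epsilon,\qquad\int_0^T\|b_j(t)e^{it\Delta}f_j\|_X^2\,dt\to0.
\]
Along a subsequence, $f_j\to f$ weakly in $X$, and $b_j\to b\in\mathcal K$ in the weak-$*$ sense. We have $\langle f,h_0\rangle=1$.

For real $\theta\in L^\infty(0,T)$ and $\phi\in C_0^\infty(\R^n)$, put
\[
\Xi_j=\int_0^T\theta(t)e^{-it\Delta}\big(b_j(t)\phi\big)\,dt,
\]
and define $\Xi$ in the same way with $b$. The sequence $\Xi_j$ is bounded in $\mathcal S$, and it converges to $\Xi$ in $\mathcal S'$ by the weak-$*$ convergence of $b_j$. Bounded sets of $\mathcal S$ are relatively compact, so $\Xi_j\to\Xi$ in $\mathcal S$. Therefore
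\[
\int_0^T\theta\,\langle be^{it\Delta}f,\phi\rangle\,dt=\langle f,\Xi\rangle=\lim_{j\to\infty}\langle f_j,\Xi_j\rangle=\lim_{j\to\infty}\int_0^T\theta\,\langle b_je^{it\Delta}f_j,\phi\rangle\,dt=0.
\]
Letting $\phi$ run through a countable dense set, we see that $b(t)e^{it\Delta}f=0$ for a.e. $t$.

For a.e. $t$, the function $b(t)$ is smooth and not identically zero. Hence $e^{it\Delta}f$ vanishes in some ball with rational center and radius. There are countably many such balls, so one of them serves for a set of times of positive measure. Lemma \ref{lem_uc} gives $f=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_obs}]
Put $W_{y,\eta}f(x)=e^{-i\eta\cdot x}f(x+y)$. By the Plancherel theorem in $\eta$,
\[
\iint|\langle W_{y,\eta}f,h_\alpha\rangle|^2\,dy\,d\eta=(2\pi)^n\|f\|^2,\qquad\iint\|W_{y,\eta}f\|_X^2\,dy\,d\eta=(2\pi)^nc_n\|f\|^2.
\]
The Galilean invariance $e^{it\Delta}W_{y,\eta}=e^{-it|\eta|^2}W_{y+2t\eta,\eta}e^{it\Delta}$ shows that
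\[
b_{y,\eta}(t)\,e^{it\Delta}W_{y,\eta}f=e^{-it|\eta|^2}W_{y+2t\eta,\eta}\big(\chi e^{it\Delta}f\big).
\]
By \eqref{boost}, we may apply Lemma \ref{lem_loc} to $W_{y,\eta}f$ and $b_{y,\eta}$. We then integrate over $(y,\eta)\in\R^{2n}$. The map $(y,\eta)\mapsto(y+2t\eta,\eta)$ preserves the measure, so
\[
\|f\|^2\le\epsilon c_n\|f\|^2+C_\epsilon c_n\int_0^T\|\chi e^{it\Delta}f\|^2\,dt.
\]
The choice $\epsilon=1/(2c_n)$ finishes the proof.
\end{proof}

The passage from observability to a stationary estimate is well known \cite{BZ}.

\begin{corollary}\label{cor}
Assume \eqref{A}. Then, uniformly in $\lambda\in\R$ and $\phi\in H^2$,
\begin{align}\label{helm}
\|\phi\|\lesssim\|(\Delta+\lambda)\phi\|+\|\sqrt a\,\phi\|.
\end{align}
Moreover, every $y\in C([0,\infty);H^1)\cap C^1([0,\infty);L^2)$ satisfies
\begin{align}\label{st}
\|y\|_{L^2_{t,x}}\lesssim\|\Box y\|_{L^2_{t,x}}+\|\sqrt a\,y\|_{L^2_{t,x}}+\sup_{t>0}\big(\|y(t)\|+\|\partial_ty(t)\|\big).
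\end{align}
\end{corollary}

\begin{proof}
We have $\|e^{it\Delta}\phi-e^{-it\lambda}\phi\|\le|t|\,\|(\Delta+\lambda)\phi\|$. Hence Theorem \ref{thm_obs} with $T=1$ gives \eqref{helm}.

For \eqref{st}, take $\theta\in C_0^\infty((0,T))$ equal to $1$ on $[1,T-1]$, with $\theta,\theta',\theta''$ bounded independently of $T$. Apply \eqref{helm} with $\lambda=\tau^2$ to $\widehat{\theta y}(\tau)$ and integrate in $\tau$. This gives
\[
\|\theta y\|_{L^2_{t,x}}\lesssim\|\Box(\theta y)\|_{L^2_{t,x}}+\|\sqrt a\,\theta y\|_{L^2_{t,x}}.
\]
The commutator $2\theta'\partial_ty+\theta''y$ is supported in two unit time intervals, so it is controlled by the last term in \eqref{st}. Finally let $T\to\infty$.
\end{proof}

\section{Proof of the decay estimates}

Let $\D(t)f$ be the solution of \eqref{ldw} with data $(0,f)$, extended by zero to $t<0$. We have $\|\D(t)\|_{2\to2}\le|t|$, and the Laplace transform of $\D$ is
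\[
R(z)=(-\Delta+za+z^2)^{-1},\qquad\Re z>0.
\]
Since $a$ depends on $x$, we separate low and high frequencies in the time variable. Fix $\rho\in\mathcal S(\R)$ such that $\hat\rho$ is real, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
\[
\D_1=\rho*\D,\qquad\tilde\rho(t)=\mathbf 1_{t>0}-\int_{-\infty}^t\rho(s)\,ds.
\]
The function $\tilde\rho$ is bounded and rapidly decreasing, and its Fourier transform is $(1-\hat\rho(\tau))/(i\tau)$.

Let $u$ solve $\Box u+a\partial_tu=F$ for $t>0$ with data $U\in H^1\times L^2$, where $F\in L^2_{t,x}$ vanishes for large $t$. Extend $u$ and $F$ by zero to $t<0$, and let $\dot u$ be the extension of $\partial_tu$ by zero. With $g=au_0+u_1$, the extended function solves
\[
\Box u+a\partial_tu=F+\delta g+\delta'u_0\quad\text{in }\R\times\R^n.
\]
We write $u=v+w$ with $v=\rho*u$. Then, for $t>0$,
\begin{align}
\label{v}
&v=\D_1g+\partial_t\D_1u_0+\D_1*F,\\
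\label{w}
&w=\tilde\rho*\dot u+\tilde\rho u_0,\qquad\partial_tw=\dot u-\rho*\dot u-\rho u_0,\qquad\nabla w=\nabla u-\rho*\nabla u,\\
\label{weq}
&\Box w+a\partial_tw=F-\rho*F-\rho g-\rho'u_0.
\end{align}
In this section $F=0$ and \eqref{A} is assumed.

\subsection{The low frequency part}

The first lemma is the argument of Combes and Thomas \cite{CT}.

\begin{lemma}\label{lem_ct}
Let $V$ be complex-valued with $\|V\|_{L^\infty}\le M$. Suppose that $S=(-\Delta+V)^{-1}$ exists and $\|S\|_{2\to2}\le M$. Then, for $1\le q\le s\le\infty$ with $\nu(q,s)<1$,
\[
\|S\|_{q\to s}+\|\nabla S\|_{2\to2}\le C(n,M,q,s).
\]
\end{lemma}

\begin{proof}
Put $K=(1-\Delta)^{-1}$ and $W=1-V$. Then $S=K+KWS=K+SWK$, so $S$ is bounded from $H^{-1}$ to $H^1$.

Let $\varphi$ be bounded and Lipschitz with $|\nabla\varphi|\le c\le1$. Conjugation by $e^\varphi$ changes $-\Delta$ by an operator of norm $O(c)$ from $H^1$ to $H^{-1}$. For small $c$ we obtain $\|e^\varphi Se^{-\varphi}\|_{2\to2}\lesssim1$. Hence, for unit cubes $Q_1,Q_2$,
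\[
\|\mathbf 1_{Q_1}S\mathbf 1_{Q_2}\|_{2\to2}\lesssim e^{-c\operatorname{dist}(Q_1,Q_2)}.
\]
Iterating the two resolvent identities gives
\[
S=\sum_{j=0}^{2n-1}(KW)^jK+(KW)^nS(WK)^n.
\]
The kernel of $K$ is positive, and that of $K^n$ is bounded and decays exponentially. Thus the last term has a kernel bounded by $Ce^{-c'|x-y|}$. The other terms are bounded from $L^q$ to $L^s$ because $K$ is, when $\nu(q,s)<1$.
\end{proof}

\begin{lemma}\label{lem_res}
Let $\Re z\ge0$ and $0<|z|\le3$. Then $R$ extends holomorphically to a neighborhood of $z$. For $l\ge0$ we have
\begin{align}\label{res1}
\|\partial_z^lR(z)\|_{q\to s}\lesssim|z|^{-1-l+\nu(q,s)}\qquad\text{if }1\le q\le s\le\infty,\ \nu(q,s)<1,
\end{align}
and, for $i=0,1$,
\begin{align}\label{res2}
\|\nabla^i\partial_z^lR(z)\|_{q\to2}\lesssim|z|^{-1-l+\frac i2+\nu(q,2)}\qquad\text{if }q=2,\text{ or if }1\le q\le2\text{ and }l\ge2n.
\end{align}
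\end{lemma}

\begin{proof}
Let $z=\sigma+i\tau$, $\phi\in H^2$ and $f=(-\Delta+za+z^2)\phi$. The real part of $\bar z\langle f,\phi\rangle$ gives
\[
|z|\,\|\sqrt a\,\phi\|^2+\sigma|z|\,\|\phi\|^2\le\|f\|\,\|\phi\|.
\]
Also $(\Delta+\tau^2)\phi=-f+za\phi+(z^2+\tau^2)\phi$, where $|z^2+\tau^2|\le2\sigma|z|$. By \eqref{helm},
\[
\|\phi\|^2\lesssim\|f\|^2+|z|^{-1}\|f\|\,\|\phi\|.
\]
The adjoint operator has the same form with $\bar z$ in place of $z$. Hence $R(z)$ exists, $\|R(z)\|_{2\to2}\lesssim|z|^{-1}$, and the Neumann series gives the holomorphic extension.

After the change of variables $x\mapsto|z|^{1/2}x$, the operator $|z|R(z)$ satisfies the assumptions of Lemma \ref{lem_ct}, uniformly in $z$. This proves both estimates for $l=0$.

In general, $\partial_z^lR$ is a linear combination of products $Rb_1R\cdots b_{d-1}R$ with $b_j\in\{a+2z,1\}$ and $1+\frac l2\le d\le l+1$. This gives \eqref{res1}, and \eqref{res2} for $q=2$. If $l\ge2n$, then $d\ge n+1$. We use $n$ factors to pass from $L^q$ to $L^2$ in equal steps, and keep the leftmost factor for the gradient.
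\end{proof}

\begin{proposition}\label{prop_low}
Let $t\in\R$ and $j\ge0$. If $1\le q\le s\le\infty$ and $\nu(q,s)<1$, then
\begin{align}\label{low1}
\|\partial_t^j\D_1(t)f\|_{L^s}\lesssim\jt^{-\nu(q,s)-j}\|f\|_{L^q}.
\end{align}
If $1\le q\le2$, $i=0,1$ and $N>0$, then
\begin{align}\label{low2}
\|\nabla^i\partial_t^j\D_1(t)f\|\lesssim\jt^{-\nu(q,2)-\frac i2-j}\|f\|_{L^q}+\jt^{-N}\|f\|.
\end{align}
\end{proposition}

\begin{proof}
Put $\psi(i\tau)=\hat\rho(\tau)$, and $\psi(z)=1$ for $|z|\le1$. Let $\Gamma_t$ be the segment $[-2i,2i]$ with the part $|z|<\frac1{2\jt}$ replaced by a semicircle in the right half-plane. For $\epsilon>0$, Fourier inversion and the Cauchy theorem give
\[
\rho*(e^{-\epsilon\,\cdot}\D)(t)=\frac1{2\pi i}\int_{\Gamma_t}e^{tz}\psi(z)R(z+\epsilon)\,dz.
\]
We let $\epsilon\to0$, differentiate in $t$ with the contour held fixed, and integrate by parts $l$ times along the contour:
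\begin{align}\label{contour}
t^l\partial_t^j\D_1(t)=\frac{(-1)^l}{2\pi i}\int_{\Gamma_t}e^{tz}\partial_z^l\big(z^j\psi(z)R(z)\big)\,dz.
\end{align}
On $\Gamma_t$ we have $|e^{tz}|\lesssim1$, and $\int_{\Gamma_t}|z|^{-1-\mu}|dz|\lesssim\jt^\mu$ for $\mu>0$. Hence \eqref{low1} follows from \eqref{res1}, with $l=0$ if $|t|\le1$ and with $l>j+1$ if $|t|\ge1$.

For \eqref{low2} with $|t|\le1$, take $l=0$ and use \eqref{res2} with $q=2$. For $|t|\ge1$, take $l\ge2n+j+N$. The terms in which a derivative falls on $\psi$ are supported in $1\le|z|\le2$. By \eqref{res2} with $q=2$, they contribute $O(|t|^{-l}\|f\|)$. In the other terms $R$ is differentiated at least $2n$ times, and \eqref{res2} gives the first term of \eqref{low2}.
\end{proof}

\subsection{The high frequency part}

Put $|U|_E^2=\|\nabla u_0\|^2+\|u_1\|^2$. The energy identity reads
\begin{align}\label{energy}
|e^{t\A}U|_E^2+2\int_0^t\|\sqrt a\,\partial_tu\|^2\,ds=|U|_E^2.
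\end{align}
In particular, $(1-\A)^{-1}=\int_0^\infty e^{-s}e^{s\A}\,ds$ is bounded for the seminorm $|\cdot|_E$. As in \cite{BCT}, we use an operator that suppresses both zero and infinite frequency, namely $B=\A(1-\A)^{-2}$.

\begin{lemma}\label{lem_B}
For $k\ge0$, $t\ge0$ and $V\in H^1\times L^2$, we have
\[
|e^{t\A}B^kV|_E\lesssim\jt^{-k/2}|V|_E.
\]
\end{lemma}

\begin{proof}
Let $u$ be the solution with data $U=(1-\A)^{-2}V$, so that $|\A^jU|_E\lesssim|V|_E$ for $j=0,1,2$. By \eqref{energy} for $u$, $\partial_tu$ and $\partial_t^2u$,
\[
\sup_{t>0}\|\partial_t^ju(t)\|+\|\sqrt a\,\partial_t^ju\|_{L^2_{t,x}}\lesssim|V|_E,\qquad j=1,2,3.
\]
We apply \eqref{st} to $y=\partial_tu$ and $y=\partial_t^2u$, for which $\Box y=-a\partial_ty$. This gives
\[
\|\partial_tu\|_{L^2_{t,x}}+\|\partial_t^2u\|_{L^2_{t,x}}\lesssim|V|_E.
\]
For $y=\partial_tu$ we also have
\[
\|\nabla y\|^2=\|\partial_ty\|^2-\frac d{dt}\int\Big(y\,\partial_ty+\frac a2y^2\Big)dx.
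\]
Therefore $\int_0^\infty|e^{t\A}BV|_E^2\,dt\lesssim|V|_E^2$. The integrand is nonincreasing, which proves the case $k=1$. The general case follows from $e^{t\A}B^k=(e^{t\A/k}B)^k$.
\end{proof}

\begin{remark}
The same proof applies to $\Box u+u+a\partial_tu=0$, because \eqref{helm} holds for all real $\lambda$. In that case the generator is invertible. Hence the solution decays in $H^1\times L^2$ like $\jt^{-k/2}\|U\|_k$. This removes the periodicity assumption from \cite{Wu} and, for the flat metric, replaces the logarithmic rate of \cite{BJ} by a polynomial one.
\end{remark}

\begin{proposition}\label{prop_high}
For $k\ge0$ and $t>0$,
\[
\|\partial w(t)\|\lesssim\jt^{-\frac k2}\|U\|_k,\qquad\|w(t)\|\lesssim\jt^{-\frac{k+1}2}\|U\|_k.
\]
\end{proposition}

\begin{proof}
Put $h=(u,\dot u)=\mathbf 1_{t>0}e^{t\A}U$ and $Jh(t)=\int_0^\infty e^{-s}h(t+s)\,ds$. The symbols of $J$ and $J-1$ are $\frac1{1-i\tau}$ and $\frac{i\tau}{1-i\tau}$. Define $\mu_k$ by
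\[
\hat\mu_k(\tau)=(1-\hat\rho(\tau))\Big(\frac{1-i\tau}{i\tau}\Big)^k.
\]
The function $\hat\mu_k-(-1)^k$ and all its derivatives belong to $L^2(\R)$. Hence $\mu_k$ is a finite measure with finite moments of all orders. Comparing symbols, we find
\[
h-\rho*h=\mu_k*(J-1)^kh,\qquad\tilde\rho*h=\mu_{k+2}*J(J-1)^{k+1}h.
\]
For $t>0$, the operator $J$ acts on $h$ as $(1-\A)^{-1}$, so
\[
(J-1)^kh(t)=e^{t\A}B^k(1-\A)^kU,\qquad J(J-1)^{k+1}h(t)=e^{t\A}B^{k+1}(1-\A)^kU.
\]
For $t<0$, both functions are $O(e^{t/2}|U|_E)$ in the seminorm $|\cdot|_E$. By Lemma \ref{lem_B},
\[
|(h-\rho*h)(t)|_E\lesssim\jt^{-\frac k2}\|U\|_k,\qquad|\tilde\rho*h(t)|_E\lesssim\jt^{-\frac{k+1}2}\|U\|_k.
\]
The conclusion follows from \eqref{w}.
\end{proof}

Theorem \ref{thm_mat} follows from \eqref{v}, \eqref{low2} and Proposition \ref{prop_high}.

\subsection{Estimates for the difference}

\begin{proof}[Proof of Theorem \ref{thm_diff}]
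By \eqref{A} and the Poincar\'e inequality on cubes,
\[
\|\phi\|^2\lesssim\|\nabla\phi\|^2+\|\sqrt a\,\phi\|^2.
\]
For $\Re z\ge0$ and $z\ne0$, it follows that
\[
|\langle(-\Delta+za)\phi,\phi\rangle|\gtrsim\|\nabla\phi\|^2+|z|\,\|\sqrt a\,\phi\|^2\gtrsim\min\{1,|z|\}\|\phi\|^2.
\]
Thus $R_0(z)=(-\Delta+za)^{-1}$ exists and $\G$ is well defined. The proof of Lemma \ref{lem_res} applies to $R_0$ as well.

For $|z|\ge1$, the same inequality gives
\[
\|R_0\sqrt a\|_{2\to2}+\|\sqrt aR_0\|_{2\to2}\lesssim|z|^{-\frac12},\qquad\|\sqrt aR_0\sqrt a\|_{2\to2}\lesssim|z|^{-1}.
\]
Hence $\partial_z^lR_0=(-1)^ll!\,R_0(aR_0)^l$ is $O(|z|^{-l})$ there. The Fourier transform of $\G-\rho*\G$ is $(1-\hat\rho(\tau))R_0(i\tau)$. So this distribution is a function for $t\neq0$, and its norm on $L^2$ is $O(t^{-N})$ for $t\ge1$ and every $N$.

Next, $\D_1-\rho*\G$ is given by \eqref{contour} with $R$ replaced by $R-R_0=-z^2R_0R$. For $|z|\le3$, the derivatives of this operator satisfy the bounds of Lemma \ref{lem_res} with one more factor $|z|$. The proof of \eqref{low2} then yields
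\[
\|(\D_1-\rho*\G)(t)g\|\lesssim t^{-\nu-1}\|g\|_{L^q}+t^{-N}\|g\|,\qquad t\ge1.
\]
It remains to write
\[
u-\G g=(\D_1-\rho*\G)g-(\G-\rho*\G)g+\partial_t\D_1u_0+w,
\]
and to use \eqref{low2} and Proposition \ref{prop_high} for the last two terms.
\end{proof}

\section{Global existence in two dimensions}

Because of the derivative loss, we cannot insert Theorem \ref{thm_mat} into the Duhamel formula. Instead we control the high frequencies by applying \eqref{st} to the nonlinear solution itself, whose dissipation is bounded by the nonlinear energy identity. For the low frequencies we use the following estimate, which is classical for the heat equation \cite{Gi}.

\begin{lemma}\label{lem_str}
Let $n=2$, $1<m\le2$ and $\alpha=\frac{2m}{m+1}$. Then $v$ in \eqref{v} satisfies
\[
\|v\|_{L^{2m}_{t,x}}\lesssim\|U\|_{L^m}+\|F\|_{L^\alpha_{t,x}}.
\]
\end{lemma}

\begin{proof}
Let $j=0,1$ and $1\le q<2m$. By \eqref{low1}, the map $f\mapsto\|\partial_t^j\D_1(\cdot)f\|_{L^{2m}_x}$ is of weak type $(q,s)$ with $\frac1s=\frac1q-\frac1{2m}$. By the Marcinkiewicz theorem it is of strong type $(m,2m)$.

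Also $\|\D_1(t)\|_{\alpha\to2m}\lesssim|t|^{-1/2}$, since $\frac1\alpha-\frac1{2m}=\frac12$. As $\alpha>1$, the Hardy--Littlewood--Sobolev inequality in $t$ bounds $\D_1*F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gwp}]
We have $m>1$ and $r\le m\le2$, so $\|U\|_{L^m}\lesssim\varepsilon$. We may assume $\varepsilon\le1$. For $T$ smaller than the lifespan, put
\[
M(T)=\sup_{0\le t\le T}\|\partial u(t)\|+\|u\|_{L^{2m}((0,T)\times\R^2)}.
\]
We claim that, with $C$ independent of $T$,
\begin{align}\label{boot}
M(T)\le C\big(\varepsilon+M(T)^{\frac{p+1}2}\big)\qquad\text{whenever }M(T)\le1.
\end{align}
The function $M$ is continuous and $M(0)\lesssim\varepsilon$. So \eqref{boot} implies $M(T)\lesssim\varepsilon$ for all $T$ if $\varepsilon$ is small. Since $\|u(t)\|\le\|u_0\|+tM(t)$, the theorem follows.

To prove \eqref{boot}, write $M=M(T)\le1$, $Y=\varepsilon+M^{(p+1)/2}$ and $F=\mathbf 1_{(0,T)}\N(u)$. We redefine $u$ for $t>T$ by continuing it as a solution of the linear equation. Then \eqref{v}--\eqref{weq} apply.

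\emph{Step 1: the nonlinearity.} In the plane, the Gagliardo--Nirenberg inequality takes the form
\begin{align}\label{gn}
\|f\|_{L^q}^q\lesssim\|f\|_{L^s}^s\|\nabla f\|^{q-s},\qquad2\le s\le q<\infty.
\end{align}
Hence $\|u\|_{L^q((0,T)\times\R^2)}\lesssim M$ for $2m\le q<\infty$. The exponents $\alpha p$, $2p$ and $p+1$ lie in this range, because $p\ge m+1$ and $m\le2$. In particular,
\begin{align}\label{F}
\|F\|_{L^\alpha_{t,x}}+\|F\|_{L^2_{t,x}}\lesssim M^p\le Y.
\end{align}

\emph{Step 2: the energy.} On an interval $I\subset[0,T]$ of length at most $1$, the oscillation of $\|u(t)\|_{L^{p+1}}^{p+1}$ is at most
\[
C\int_I\!\int|u|^p|\partial_tu|\,dx\,dt\lesssim M^{p+1}.
\]
We compare $\|u(t)\|_{L^{p+1}}^{p+1}$ with its initial value if $t\le1$, and with its average over $[t-1,t]$ if $t\ge1$. This gives $\|u(t)\|_{L^{p+1}}^{p+1}\lesssim Y^2$ on $[0,T]$.

On $[0,T]$, the term $\N(u)\partial_tu$ is the time derivative of a function bounded by $C|u|^{p+1}$. The energy identity on $[0,T]$ and \eqref{energy} on $[T,\infty)$ therefore give
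\begin{align}\label{nlen}
\sup_{t>0}\|\partial u(t)\|+\|\sqrt a\,\dot u\|_{L^2_{t,x}}\lesssim Y.
\end{align}

\emph{Step 3: the two frequency parts.} By \eqref{w}, \eqref{nlen} and the Young inequality in $t$,
\[
\sup_{t>0}\big(\|w(t)\|+\|\partial w(t)\|\big)+\|\sqrt a\,w\|_{L^2_{t,x}}+\|\sqrt a\,\partial_tw\|_{L^2_{t,x}}\lesssim Y.
\]
Then \eqref{weq} and \eqref{F} give $\|\Box w\|_{L^2_{t,x}}\lesssim Y$. By \eqref{st} we obtain $\|w\|_{L^2_{t,x}}\lesssim Y$, and \eqref{gn} with $s=2$ yields $\|w\|_{L^{2m}_{t,x}}\lesssim Y$. Finally, Lemma \ref{lem_str} and \eqref{F} give $\|v\|_{L^{2m}_{t,x}}\lesssim Y$. Together with \eqref{nlen}, this proves \eqref{boot}.
\end{proof}

\section{Blow-up of solutions}

In this section $\N(u)=|u|^p$, $p'=\frac p{p-1}$, $g=au_0+u_1$ and $L^*=\partial_t^2-\Delta-a\partial_t$. A global solution satisfies
\begin{align}\label{weak}
\iint|u|^p\Phi\,dx\,dt+\int\big(g\Phi(0)-u_0\partial_t\Phi(0)\big)\,dx=\iint u\,L^*\Phi\,dx\,dt
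\end{align}
for every compactly supported $\Phi\in W^{2,\infty}([0,\infty)\times\R^n)$. We fix a smooth function $\eta:[0,\infty)\to[0,1]$ with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$.

\subsection{The subcritical case}

For $R\ge1$, let $Q_R=[0,R^2]\times\{|x|\le R\}$ and
\[
\Phi_R=\big(\eta(t/R^2)\,\eta(|x|/R)\big)^l,
\]
where $l\ge2p'$ is an integer. Then $|L^*\Phi_R|\lesssim R^{-2}\Phi_R^{1/p}$, and $L^*\Phi_R=0$ in $Q_R$. By \eqref{weak} and the H\"older inequality,
\begin{align}\label{test1}
\iint|u|^p\Phi_R+\int g\Phi_R(0)\le CR^{\frac{n+2}{p'}-2}\Big(\iint_{Q_R^c}|u|^p\Phi_R\Big)^{\frac1p}.
\end{align}
The Young inequality then gives
\begin{align}\label{test2}
\frac12\iint_{Q_R}|u|^p+\int g\Phi_R(0)\le CR^{n-\frac2{p-1}},
\end{align}
where $C$ does not depend on $u$ or $R$.

\begin{proof}[Proof of Proposition \ref{prop_bu}]
Suppose that $u$ is global. In case (i), \eqref{test2} shows that $u\in L^p_{t,x}$. Since $\frac{n+2}{p'}\le2$, the right-hand side of \eqref{test1} tends to zero as $R\to\infty$. This contradicts $\int g\,dx>0$. In case (ii), we have $\int g\Phi_R(0)\gtrsim\varepsilon R^{n-k}$, which contradicts \eqref{test2} for large $R$.
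\end{proof}

\subsection{Blow-up above the Fujita exponent}

We test the equation with an approximate solution of the adjoint equation. This device is familiar from \cite{YZ}; here the test function is a guided wave of high frequency. Put
\[
\beta(p)=\frac n2-\frac{3-p}{p(p-1)}.
\]
This function is increasing on $(1,3)$, and $\beta(p)=\frac13$ is the equation defining $p_*(n)$. For $n\ge3$,
\[
\beta\Big(1+\frac2n\Big)=\frac{n(4-n)}{2(n+2)}\le\frac3{10},\qquad\beta\Big(1+\frac4{n+2}\Big)=\frac{2n}{n+6}>\frac13.
\]
Hence $1+\frac2n<p_*(n)<1+\frac4{n+2}$, and the assumptions of Theorem \ref{thm_bu} imply
\begin{align}\label{expo}
\beta:=\beta(p)<\frac13,\qquad\frac n2+1-\frac2{p-1}<0.
\end{align}

\begin{proof}[Proof of Theorem \ref{thm_bu}]
Write $s=|(x_1,\dots,x_{n-1})|$ and $y=x_n$. Take nonzero $\zeta\in C_0^\infty((1,2))$ and $\zeta_1\in C_0^\infty((-1,1))$ with values in $[0,1]$. Fix $\varepsilon\in(0,1]$, and let $u$ be the solution with data
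\[
u_0=0,\qquad u_1=\varepsilon\cos(\lambda s)\,\zeta(s)\,\zeta_1(y).
\]
We suppose that $u$ is global for a sequence $\lambda\to\infty$ and derive a contradiction. All constants below are independent of $\lambda$.

\emph{Step 1: bounded time intervals.} Fix $T_0>0$. The linear solution $u_L=\D(t)u_1$ is bounded in $H^1$ for $t\le T_0$ and supported in a fixed ball. For each $t$ it tends weakly to zero as $\lambda\to\infty$. Since $2p<\frac{2n}{n-2}$, the Rellich theorem and dominated convergence give $\int_0^{T_0}\|u_L\|_{L^{2p}}^p\,dt\to0$. Moreover,
\[
\|(u-u_L)(t)\|_{H^1}\le C(T_0)\int_0^t\big(\|u_L\|_{L^{2p}}^p+\|u-u_L\|_{H^1}^p\big)\,dt'.
\]
A continuity argument shows that $u-u_L\to0$ in $C([0,T_0];H^1)$. Consequently,
\begin{align}\label{early}
\iint_K|u|^p\,dx\,dt\to0\qquad\text{for every bounded }K\subset[0,\infty)\times\R^n.
\end{align}

\emph{Step 2: the guided wave.} Let $\kappa=\lambda^{1/2}e^{-i\pi/4}$, so that $\kappa^2=-i\lambda$. Let $\vartheta\in C_0^\infty((-2,2))$ be equal to $1$ on $[-\frac32,\frac32]$, and put
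\[
\varphi(y)=\begin{cases}\cos\dfrac{\pi y}2+\dfrac\pi{2\kappa}&(|y|\le1),\\[8pt]\dfrac\pi{2\kappa}e^{-\kappa(|y|-1)}\vartheta(y)&(|y|>1).\end{cases}
\]
The values and first derivatives match at $y=\pm1$, so $\varphi\in W^{2,\infty}$. By the assumption on $a$,
\begin{align}\label{quasi}
|\varphi|\lesssim1,\qquad|a\varphi|+\Big|\varphi''+\frac{\pi^2}4\varphi+i\lambda a\varphi\Big|\lesssim\lambda^{-\frac12}.
\end{align}
With $\theta=\frac{\pi^2}{8\lambda}$, we define
\[
\Psi=A\,\zeta(s-t)\,\varphi(y),\qquad A=s^{-\frac{n-2}2}e^{i\lambda(t-s)+i\theta t}.
\]
A direct computation gives
\begin{align*}
L^*\Psi&=-A\zeta\Big(\varphi''+\frac{\pi^2}4\varphi+i\lambda a\varphi\Big)-A(i\theta\zeta-\zeta')\,a\varphi\\
&\quad+A\Big[\Big(\frac{(n-2)(n-4)}{4s^2}-\theta^2\Big)\zeta-2i\theta\zeta'\Big]\varphi.
\end{align*}
Let $T=\lambda^{3/2}$ and $\Phi=\eta(t/T)\Psi$. The function $\Phi$ is supported in
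\[
\Sigma=\{t\ge0,\ 1\le s-t\le2,\ |y|\le2\}
\]
and vanishes for $t\ge2T$. Since $|\partial_t\Psi|\lesssim\lambda|A|$ and $\lambda/T=\lambda^{-1/2}$, we obtain from \eqref{quasi}
\begin{align}\label{Phi}
|\Phi|\lesssim\jt^{-\frac{n-2}2},\qquad|L^*\Phi|\lesssim\big(\lambda^{-\frac12}+\jt^{-2}\big)\jt^{-\frac{n-2}2}.
\end{align}

\emph{Step 3: the contradiction.} For $R=1,2,4,\dots$, let $\Sigma_R=\Sigma\cap\{R\le1+t<2R\}$. This set has measure $O(R^{n-1})$ and lies in $Q_{6R}$. Since $p\ge1+\frac2n$ and $\|u_1\|_{L^1}\lesssim1$, the estimate \eqref{test2} gives
\[
m_R:=R^{\frac2{p-1}-n}\iint_{\Sigma_R}|u|^p\,dx\,dt\lesssim1.
\]
By \eqref{early}, $m_R\to0$ as $\lambda\to\infty$, for each fixed $R$. Now \eqref{weak}, \eqref{Phi} and the H\"older inequality on each $\Sigma_R$ yield
\[
\Big|\int u_1\Phi(0)\,dx\Big|\lesssim\sum_Rm_RR^{\frac n2+1-\frac2{p-1}}+\sum_Rm_R^{1/p}R^{\beta-2}+\lambda^{-\frac12}\sum_{R\le3T}R^\beta.
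\]
By \eqref{expo}, the first two sums tend to zero by dominated convergence. The last term tends to zero because $\beta<\frac13$ and $\lambda^{1/2}=T^{1/3}$. On the other hand,
\[
\Re\int u_1\Phi(0)\,dx\to\frac\varepsilon2\int s^{-\frac{n-2}2}\zeta(s)^2\zeta_1(y)\cos\frac{\pi y}2\,dx>0.
\]
This contradiction shows that $u$ blows up in finite time for all large $\lambda$.
\end{proof}

\end{document}
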